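# A strong Feller Wasserstein diffusion in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge1$ we construct a diffusion on the space of probability measures on the $d$-torus, as the pathwise unique solution of an explicit Dean–Kawasaki equation with space-time white noise. It starts from every measure. Its quadratic variation is given by Otto's metric, and it satisfies Varadhan's formula for $W_2$. Its semigroup maps bounded Borel functions to $W_1$-Lipschitz functions at rate $t^{-\gamma}$, where $\gamma$ can be taken arbitrarily close to $1/2$. This noise makes nonlinear Fokker–Planck equations, Hamilton–Jacobi–Bellman equations and non-monotone mean field game systems well posed, with idiosyncratic noise and with data that are only measurable in the measure.

## 1. Introduction

Let $\mathbb T=\mathbb R^d/\mathbb Z^d$ and let $\mathcal P$ be the set of probability measures on $\mathbb T$. Two properties are wanted from an analogue of Brownian motion on $\mathcal P$ (see the introductions of [DH, DMS]).

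* **(W)** It is a *Wasserstein diffusion*: its local variance is the squared Wasserstein gradient, and its small-time large deviations are governed by $W_2^2$.
* **(S)** It *smooths*: its semigroup maps bounded functions to Lipschitz functions, with a constant that is integrable at $t=0$. This is what is needed to solve nonlinear PDEs on $\mathcal P$ pointwise.

### Previous results

*Wasserstein diffusions.* For $d=1$ these were constructed by von Renesse–Sturm [RS] and Konarovskyi–von Renesse [KR]. For $d\ge2$ there are Dirichlet form constructions by Dello Schiavo [DS], Ren–Wang [RW] and Sturm [Stu]; see also [GW]. Property (S) is not known for any of them. It fails for the Dirichlet–Ferguson diffusion of [DS], which lives on atomic measures whose masses never change.

*Smoothing.* Stannat [Sta] proved Lipschitz smoothing for certain Fleming–Viot processes, with a constant that may blow up exponentially. Delarue and Hammersley [DH] obtained (S) on $\mathcal P_2(\mathbb R)$, at rate $t^{-\gamma}$ with $\gamma>3/4$. Their process is not a Wasserstein diffusion, and they leave $d\ge2$ open. Its extensions to idiosyncratic noise [DL] and to mean field games [DO] are also one-dimensional.

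*PDEs.* For $d\ge2$, Delarue, Martini and Sodini [DMS] solve HJB equations driven by the Dirichlet–Ferguson Laplacian. Their solutions are Sobolev functions, defined almost everywhere on atomic measures. They leave open the inclusion of idiosyncratic noise.

*Dean–Kawasaki equations.* With white noise and the usual drifts, these have only finite particle solutions or none [KLR, DK]. Well-posedness for densities is known for correlated noise [FG].

To our knowledge, no process with both (W) and (S) was known in any dimension, and (S) had been established only for $d=1$.

### The main theorem

Put $A=-\Delta$. Let $W$ be a cylindrical Wiener process on $U=L^2(\mathbb T;\mathbb R^d)$. We study the Itô equation
$$d\rho=-A^s\big(A^k\rho-\rho^{-q}\big)\,dt-\sqrt2\,\operatorname{div}(\sqrt\rho\,dW).\tag{1.1}$$
Throughout, $s,k>d/2+2$ are integers, $q>d+1$, and
$$\theta:=\frac{s+d/2}{s+k},\qquad \gamma:=\frac12\Big(1+\theta+\frac1q\Big)<\frac34 .$$
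For fixed $s$, we have $\gamma\downarrow1/2$ as $k,q\to\infty$.

A *solution* is a continuous adapted $\mathcal P$-valued process with the following properties almost surely. For $t>0$ it has a density, which is strictly positive and continuous on $(0,\infty)\times\mathbb T$ and lies in $L^2_{\rm loc}((0,\infty);W^{k,2})$. Moreover (1.1) holds against smooth test functions on compact subintervals of $(0,\infty)$.

For a smooth cylinder function $F(\mu)=\Phi(\langle\varphi_1,\mu\rangle,\dots,\langle\varphi_l,\mu\rangle)$, the Wasserstein gradient is $DF=\sum_i\partial_i\Phi\,\nabla\varphi_i$. For $m\in C([0,1];\mathcal P)$, put
$$I_\mu(m)=\frac14\int_0^1|\dot m_t|_{W_2}^2\,dt$$
if $m$ is $W_2$-absolutely continuous with $m_0=\mu$, and $I_\mu(m)=\infty$ otherwise.

**Theorem 1.** *Let $d\ge1$.*

**(a)** *For every $\mu\in\mathcal P$, equation (1.1) has a pathwise unique solution with $\rho_0=\mu$. It is adapted to $W$ and defines a Feller semigroup $P_t$ on $\mathcal P$.*

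**(b)** *For every bounded Borel $F$, every $t>0$ and all $\mu,\nu\in\mathcal P$,*
$$|P_tF(\mu)-P_tF(\nu)|\le C\,(t\wedge1)^{-\gamma}e^{-t/2}\,\|F\|_\infty\,\|\mu-\nu\|_{H^{-s}}.$$
*The same bound therefore holds with $W_1(\mu,\nu)$ or $W_2(\mu,\nu)$ on the right.*

**(c)** *For smooth cylinder $F$, the process $F(\rho_t)$ is a semimartingale with quadratic variation $2\int_0^t\!\int|DF(\rho_r)|^2d\rho_r\,dr$.*

*As $\varepsilon\to0$, the paths $(\rho_{\varepsilon t})_{t\le1}$ satisfy the large deviation upper bound with speed $1/\varepsilon$ and rate $I_\mu$. If $\mu$ has a density, the lower bound holds too. In that case, for all $\nu\in\mathcal P$ and $r>0$,*
$$\lim_{t\to0}t\log\mathbb P_\mu\big(W_2(\rho_t,\nu)<r\big)=-\tfrac14\big(W_2(\mu,\nu)-r\big)_+^2 .$$

**(d)** *There is a unique invariant probability measure $\pi$. It has full support, $P_t(\mu,\cdot)\ll\pi$ for all $t>0$ and all $\mu$, and $\sup_\mu\|P_t(\mu,\cdot)-\pi\|_{TV}\le Ce^{-t/2}$.*

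No exponent below $1/2$ is possible in (b); see Remark 4.1. Theorem 2 (§7) solves Fokker–Planck and HJB equations with this noise, with idiosyncratic noise and measurable data, at every point of $\mathcal P$. Theorem 3 (§8) restores uniqueness for mean field game systems.

The drift in (1.1) is chosen for its effect. We do not claim that the process is canonical or reversible.

**Idea.** In $H^{-s}$, the Hilbert–Schmidt distance between the noise coefficients at two densities is a constant times their Hellinger distance. The drift is the $H^{-s}$ gradient flow of a convex energy whose dissipation dominates the squared Hellinger distance. So (1.1) is a monotone equation, despite the white noise and the square root. The remaining dissipation pays for a Girsanov coupling.

## 2. Basic estimates

Let $H^r$ be the space of mean-zero distributions with
$$\|z\|_r^2=\sum_{n\ne0}|2\pi n|^{2r}|\hat z(n)|^2<\infty.$$
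We use the same expression as a seminorm on densities. It increases with $r$. Write $H=H^{-s}$, with norm $\|\cdot\|$ and scalar product $(\cdot,\cdot)$. The bracket $\langle\cdot,\cdot\rangle$ is the $L^2$ duality.

Since $H^s\subset C^2$ and $H^{s-1}\subset C^1$,
$$\|\mu-\nu\|\le CW_1(\mu,\nu),\qquad\|\Delta\mu\|\le C,\qquad\|\operatorname{div}J\|_{1-s}\le C\|J\|_{L^1}\tag{2.1}$$
for $\mu,\nu\in\mathcal P$ and vector fields $J$. Thus $\mathcal P$ is a compact convex subset of $1+H$, on which $\|\cdot\|$ metrizes weak convergence.

For $g\in L^2(\mathbb T)$, define $\Sigma[g]:U\to H$ by $\Sigma[g]h=-\sqrt2\operatorname{div}(gh)$. Its adjoint is $z\mapsto\sqrt2\,g\nabla A^{-s}z$. Summing over the Fourier basis gives
$$\|\Sigma[g]\|_{HS}^2=c\,\|g\|_{L^2}^2,\qquad c=2\sum_{n\neq0}|2\pi n|^{2-2s}\le1.\tag{2.2}$$
For the last bound, note that $2s-2\ge d+3$ and that at most $2d(3j)^{d-1}$ lattice points have $|n|_\infty=j$.

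Let $\mathcal P_+$ be the set of strictly positive elements of $1+H^k$. It is dense in $\mathcal P$. On $\mathcal P_+$ define the convex energy
$$V(\rho)=\tfrac12\|\rho\|_k^2+\frac1{q-1}\int\rho^{1-q},\qquad V'(\rho)=A^k\rho-\rho^{-q},$$
and put $V=\infty$ elsewhere. We also consider the forced equation
$$d\rho=\big(-A^sV'(\rho)+f_t\big)dt+\Sigma[\sqrt\rho]\,dW,\tag{2.3}$$
where $f$ is progressive with paths in $L^2_{\rm loc}([0,\infty);H)$.

**Lemma 2.1.** *Let $\rho$ solve (2.3) and let $\nu\in\mathcal P_+$. There is a martingale $N^\nu$ with $N_0^\nu=0$ and $d\langle N^\nu\rangle\le C\,dt$ such that, for $0\le r\le t$,*
$$\tfrac12\|\rho_t-\nu\|^2\le\tfrac12\|\rho_r-\nu\|^2+\int_r^t\Big[V(\nu)-V(\rho)+(f,\rho-\nu)+\frac c2\Big]du+N^\nu_t-N^\nu_r.\tag{2.4}$$
*Moreover,*
$$\int_0^T\Big(\|\rho\|_k^2+\int\rho^{-q}\Big)dt\le C\Big(1+T+\int_0^T\|f\|\,dt\Big)+2N^1_T.\tag{2.5}$$
*Let $\sigma$ solve (2.3) with the same $W$ and with forcing $\tilde f$. Put $\delta=\sigma-\rho$ and*
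$$\Lambda=\|\delta\|_k^2+\int(\rho^{-q}-\sigma^{-q})\,\delta\ \ge\ \|\delta\|_k^2.$$
*Then, for a martingale $N$,*
$$d\|\delta\|^2\le\big[-\tfrac74\Lambda+2(\tilde f-f,\delta)\big]dt+dN,\qquad d\langle N\rangle\le\|\delta\|^2\Lambda\,dt.\tag{2.6}$$

*Proof.* We use Itô's formula for the squared norm in the Gelfand triple $H^k\subset H\subset H^{-2s-k}$ [LR, Theorem 4.2.5]. In this triple, the pairing of $A^sg$ with $z\in H^k$ is $\langle g,z\rangle$. The formula applies after localization on $[r,t]$ with $r>0$, and we then let $r\to0$.

Since $\|\Sigma[\sqrt\rho]\|_{HS}^2=c$, convexity of $V$ gives (2.4). For (2.5), take $\nu=1$ and use
$$\langle V'(\rho),\rho-1\rangle\ge\|\rho\|_k^2+\tfrac12\int\rho^{-q}-2^{q-1}.$$

For $a>b>0$, Cauchy–Schwarz and $1/r\le1+qr^{-q-1}$ give
$$4(\sqrt a-\sqrt b)^2\le(a-b)\int_b^a\frac{dr}r\le(a-b)\big(a-b+b^{-q}-a^{-q}\big).$$
Hence $\|\Sigma[\sqrt\sigma]-\Sigma[\sqrt\rho]\|_{HS}^2\le\Lambda/4$ by (2.2). The term $-A^sV'$ contributes $-2\Lambda\,dt$ to $d\|\delta\|^2$, and (2.6) follows. ∎

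In particular, solutions of (1.1) are pathwise unique, also up to stopping times. For any two of them, $\|\delta_t\|^2$ is a supermartingale and
$$\mathbb E\|\delta_t\|^2\le e^{-t}\|\delta_0\|^2.\tag{2.7}$$

## 3. Existence and positivity

There is no maximum principle, and the noise is too rough to apply Itô's formula to $V(\rho)$. We control the Moreau envelopes of the energy instead.

For $n\ge2$ and $r\in\mathbb R$, put
$$\psi_n(r)=\int_r^\infty(u\vee n^{-1})^{-q}\,du,\qquad a_n(r)=\sqrt{(r\vee n^{-1})\wedge n}.$$
Let $V_n(x)=\frac12\|x\|_k^2+\int\psi_n(x)$ on $1+H^k$. This functional is convex and $C^1$, satisfies $0\le V_n\le V$, and has compact sublevel sets in $1+H$.

Let $\mu\in\mathcal P_+$. Let $\mathfrak f(t,\omega,x)\in H$ be progressive, bounded, and uniformly Lipschitz in $x\in1+H$. Consider
$$dX=\big(-A^sV_n'(X)+\mathfrak f(t,X)\big)dt+\Sigma[a_n(X)]\,dW,\qquad X_0=\mu.\tag{3.1}$$
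The functions $\psi_n'$ and $a_n$ are bounded and Lipschitz, and $4(a_n')^2\le1+\psi_n''$. So the coefficients are hemicontinuous, coercive and of linear growth. They are weakly monotone by the computation giving (2.6). Under these four conditions, the Krylov–Rozovskii theorem [LR, Theorem 4.2.4] gives a unique solution $X=X^n$. It is continuous in $1+H$ and locally square integrable in $1+H^k$.

Write
$$Q_\tau V_n(x)=\inf_\nu\Big\{V_n(\nu)+\frac{\|x-\nu\|^2}{2\tau}\Big\},$$
and likewise for $V$, with $Q_0V=V$. These quantities decrease in $\tau$, and $Q_\tau V\le V(1)+C/\tau$ on $\mathcal P$.

**Lemma 3.1.** *Let $K\ge1$ and $\|\mathfrak f\|\le K$. Suppose that $\|\Sigma[a_n(X)]\|_{HS}\le K$ before a stopping time $\zeta$. For each $T$ there is a random variable $\xi\ge0$ with $\mathbb P(\xi>x)\le Ce^{-x/C}$ such that*
$$Q_{2^{-j}}V_n(X_u)\le Q_uV(\mu)+Cj+\xi\qquad\text{for all } j\ge1,\ u\le T\wedge\zeta.$$
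*The constant $C$ depends only on $K$ and $T$.*

*Proof.* We compare $X$ with a running average, as in last-iterate bounds for stochastic gradient descent [SZ]. Fix $j$, put $\eta=2^{-j-1}$, and let $t=i\eta$ with $1\le i\le\lceil T/\eta\rceil$. On $[0,t]$, set $\tau_u=t+\eta-u$ and solve
$$\dot\nu=p:=(X-\nu)/\tau,$$
where $\nu_0$ attains $Q_{t+\eta}V_n(\mu)$. The path $\nu$ is adapted and absolutely continuous in $1+H^k$.

Put $E=V_n(\nu)+\|X-\nu\|^2/(2\tau)$. Before $\zeta$, Itô's formula gives
$$dE\le\Big[-\tfrac12\|p\|^2-\langle V_n'(X)-V_n'(\nu),p\rangle+K\|p\|+\frac{K^2}{2\tau}\Big]du+dN,$$
with $d\langle N\rangle\le K^2\|p\|^2du$. The term involving $V_n'$ is nonpositive by convexity. Also $K\|p\|\le\frac14\|p\|^2+K^2$ and $\int_0^t du/\tau\le Cj$. Therefore
$$E_u\le E_0+Cj+\xi_{ij},\qquad\xi_{ij}=\sup_{u\le t\wedge\zeta}\Big(N_u-\frac{\langle N\rangle_u}{4K^2}\Big).$$
The exponential supermartingale inequality gives $\mathbb P(\xi_{ij}>x)\le e^{-x/(2K^2)}$.

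For $u\in[t-\eta,t]$ we have $\tau_u\le2^{-j}$. Hence $Q_{2^{-j}}V_n(X_u)\le E_u$, while $E_0\le Q_uV(\mu)$. Take $\xi=\sup_{i,j}(\xi_{ij}-4K^2j)_+$. A union bound finishes the proof, since $\sum_j2^je^{-2j}<\infty$. ∎

**Lemma 3.2.** *Let $L\ge1$ and suppose that $Q_{2^{-j}}V_n(x)\le Lj$ for all $j\ge1$. Then $\|x\|_{k-1}\le C\sqrt L$. There is also $M(L)$, independent of $n$ and $x$, such that $M(L)^{-1}\le x\le M(L)$ on $\mathbb T$ whenever $n\ge M(L)$.*

*Proof.* The minimizers $\nu_j$ satisfy $\|\nu_j\|_k^2\le2Lj$ and $\|x-\nu_j\|^2\le2^{1-j}Lj$. Interpolate $\nu_{j+1}-\nu_j$ between $H$ and $H^k$ and sum. With $a=1/(2s+2k)$, this gives
$$\|x-\nu_j\|_\infty\le C\|x-\nu_j\|_{k-1}\le C\sqrt{Lj}\;2^{-aj}.\tag{3.2}$$
Taking $j=1$ proves the upper bounds.

Let $m_j=\max(\min\nu_j,1/n)\le1$. The function $\nu_j$ is $C\sqrt{Lj}$-Lipschitz, so $\nu_j\le2m_j$ on a ball of radius $m_j/(C\sqrt{Lj})$. As in the positivity argument for thin films [BF],
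$$Lj\ge\int\psi_n(\nu_j)\ge C^{-1}m_j^{\,d+1-q}(Lj)^{-d/2}.$$
Thus $m_j\ge C^{-1}(Lj)^{-b}$ with $b=(1+d/2)/(q-d-1)$. Choose $j=j(L)$ so that the bound (3.2) is at most half of this lower bound. If $1/n$ is smaller than this lower bound, then $m_j=\min\nu_j$, and so $\min x\ge m_j/2$. ∎

**Proposition 3.3.** *For $\mu\in\mathcal P_+$, equation (2.3) with $f_t=\mathfrak f(t,\rho_t)$ has a solution that is positive and continuous on $[0,\infty)\times\mathbb T$. For fixed $K$ and $0\le t_0\le T$, the variable*
$$\sup_{t_0\le t\le T}\big(\|\rho_t\|_{k-1}+\|1/\rho_t\|_\infty\big)\tag{3.3}$$
*is bounded in probability, uniformly over all data with $\|\mathfrak f\|\le K$ and $Q_{t_0}V(\mu)\le K$.*

*Proof.* First apply both lemmas with $\zeta=\infty$ and a constant $K$ depending on $n$. They show that $X^n$ is locally bounded in $1+H^{k-1}$. By interpolation it is continuous in $(t,x)$.

Let $\zeta_n$ be the first time at which $\min X^n\le1/n$ or $\max X^n\ge n$. Before $\zeta_n$, the process $X^n$ is a probability density and solves (2.3). By monotonicity it agrees there with every $X^{n'}$, $n'>n$. Its noise coefficient has Hilbert–Schmidt norm at most $1$ there.

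Now apply the lemmas with $\zeta=\zeta_n$, so that the constants do not depend on $n$. Let $L=V(\mu)+C+x$. If $n>M(L)$, then $\zeta_n>T$ on the event $\{\xi\le x\}$. Hence $\zeta_n\uparrow\infty$ almost surely, which defines $\rho$. The same lemmas with $L=K+C+x$ give the bound on (3.3). ∎

**Proof of Theorem 1(a).** Given $\mu\in\mathcal P$, take $\mu_i\in\mathcal P_+$ with $\mu_i\to\mu$, and let $\rho^i$ be the corresponding solutions. By the supermartingale maximal inequality, $\rho^i$ converges in probability, uniformly in time, to a continuous $\mathcal P$-valued process $\rho$.

For $t_0>0$, the function $Q_{t_0}V$ is bounded on $\mathcal P$. By (3.3) and interpolation, the convergence therefore holds in $C([t_0,T]\times\mathbb T)$, and the limit is strictly positive. So we can pass to the limit in the equation. Fatou's lemma in (2.5) gives the required $H^k$ integrability.

By construction, $\rho$ is an adapted measurable function of $W$. Pathwise uniqueness and (2.7) give the Markov and Feller properties in the usual way. ∎

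By (2.5), the equation also holds against test functions from time $0$. The martingale part of $\langle\varphi,\rho_t\rangle$ is $\sqrt2\int_0^t\langle\sqrt\rho\,\nabla\varphi,dW\rangle$. The finite-dimensional Itô formula now gives the first assertion of Theorem 1(c).

## 4. Smoothing

We use coupling by change of measure with a singular drift, a method due to F.-Y. Wang [W].

Let $\mu,\nu\in\mathcal P_+$ and $T\le1$, and let $\rho$ solve (1.1) from $\mu$. On $[0,T)$, let $\sigma$ solve (2.3) from $\nu$ with forcing $(\rho_t-\sigma_t)/(T-t)$. It exists by Proposition 3.3, applied on each $[0,T']$, $T'<T$, to $\mathfrak f(t,x)=(\rho_t-\Pi x)/(T-t)$. Here $\Pi$ is the metric projection of $1+H$ onto $\mathcal P$.

Put $w=1-t/T$ and $y=(\sigma-\rho)/w$. The forcing then equals $-y/T$. By (2.6),
$$d\|y\|^2\le-\tfrac74w^{-2}\Lambda\,dt+dN,\qquad d\langle N\rangle\le\|y\|^2w^{-2}\Lambda\,dt.$$
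So both $\|y\|^2$ and $\|y\|^4$ are supermartingales. Together with (2.5), this gives
$$\mathbb E\|y_t\|^4\le\|\mu-\nu\|^4,\quad\mathbb E\int_0^T\|y\|_k^2\,dt\le\|\mu-\nu\|^2,\quad\mathbb E\int_0^T\!\!\int\sigma^{-q}\le C.\tag{4.1}$$
Also $\|y\|$ is almost surely bounded, so $\sigma_t\to\rho_T$ as $t\uparrow T$.

**The cost of the coupling.** The forcing equals $\Sigma[\sqrt\sigma]h$, where
$$h=-\frac{\nabla A^{-1}y}{T\sqrt{2\sigma}}.\tag{4.2}$$
By Sobolev embedding and interpolation,
$$\|\nabla A^{-1}y\|_\infty\le C\|y\|_{d/2}\le C\|y\|^{1-\theta}\|y\|_k^\theta.$$
Moreover $\int\sigma^{-1}\le(\int\sigma^{-q})^{1/q}$. Let $p=1-\theta-1/q=2-2\gamma>1/2$. Hölder's inequality on $\Omega\times[0,T]$ gives
$$\mathcal E:=\mathbb E\int_0^T\|h\|_U^2\,dt\le\frac C{T^2}\Big(\mathbb E\int_0^T\|y\|^{\frac{2(1-\theta)}p}\Big)^{p}\Big(\mathbb E\int_0^T\|y\|_k^2\Big)^{\theta}\Big(\mathbb E\int_0^T\!\!\int\sigma^{-q}\Big)^{1/q}.$$
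Since $2(1-\theta)/p\le4$, the bounds (4.1) yield
$$\mathcal E\le CT^{-2\gamma}\|\mu-\nu\|^2.\tag{4.3}$$

**Change of measure.** Let
$$R=\exp\Big(-\int_0^T\langle h,dW\rangle-\tfrac12\int_0^T\|h\|_U^2\,dt\Big).$$
Stop $h$ when $\int\|h\|_U^2$ reaches $n$, and apply Girsanov's theorem. On the event $\{\int_0^T\|h\|_U^2<n\}$, the solution of (1.1) from $\nu$ driven by the shifted Wiener process equals $\sigma$. It therefore equals $\rho_T$ at time $T$. Letting $n\to\infty$, we obtain for bounded $F\ge0$
$$P_TF(\nu)\ge\mathbb E[RF(\rho_T)]\ge\mathbb E[(1+\log R)F(\rho_T)].$$
For general bounded $F$, apply this to $\|F\|_\infty\pm F$ and use $\mathbb E\log R=-\mathcal E/2$. The result is
$$\Big|P_TF(\nu)-P_TF(\mu)+\mathbb E\Big[F(\rho_T)\int_0^T\langle h,dW\rangle\Big]\Big|\le\mathcal E\,\|F\|_\infty.\tag{4.4}$$

**Proof of Theorem 1(b).** By (4.4),
$$|P_TF(\nu)-P_TF(\mu)|\le\min(2,\sqrt{\mathcal E}+\mathcal E)\,\|F\|_\infty\le2\sqrt{\mathcal E}\,\|F\|_\infty.$$
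With (4.3), this proves (b) for $T\le1$ and $\mu,\nu\in\mathcal P_+$. For continuous $F$, it extends to all $\mu,\nu$ by the Feller property. It is then a total variation bound, so it holds for Borel $F$. For $t>1$, write $P_t=P_{t-1}P_1$ and use (2.7). ∎

**Remark 4.1.** Take $\mu=1$ and $\nu=1+K\sqrt t\cos2\pi x_1$, with $K\sqrt t\le1/2$. Both $\|\mu-\nu\|$ and $W_2(\mu,\nu)$ are of order $K\sqrt t$. By (2.4), $\mathbb E\|\rho_t-\rho_0\|^2\le Ct$ from either starting point. For large fixed $K$, Chebyshev's inequality gives an indicator $F$ with $P_tF(\mu)-P_tF(\nu)\ge1/2$. So no exponent below $1/2$ is possible in (b), even for $W_2$.

## 5. Small-time large deviations and ergodicity

The rescaled process $\rho_{\varepsilon t}$ has the law of the solution of
$$dX=-\varepsilon A^sV'(X)\,dt+\Sigma[\sqrt X]\big(h\,dt+\sqrt\varepsilon\,dW\big),\qquad X_0=\mu,\tag{5.1}$$
with $h=0$. As $\varepsilon\to0$, the singular drift could leave behind a reflection at the boundary of $\mathcal P$. The next lemma shows that it does not.

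**Lemma 5.1.** *Let $\varepsilon\to0$ along a sequence, and let $X^\varepsilon$ solve (5.1) with a progressive control $h^\varepsilon$. Put*
$$f^\varepsilon=\Sigma[\sqrt{X^\varepsilon}]h^\varepsilon,\qquad B^\varepsilon_t=\int_0^tf^\varepsilon du,\qquad a^\varepsilon=\tfrac12\int_0^1\|h^\varepsilon\|_U^2\,dt.$$
*If $\sup_\varepsilon\mathbb Ea^\varepsilon<\infty$, then $(X^\varepsilon,B^\varepsilon,a^\varepsilon)$ is tight in $C([0,1];\mathcal P\times H)\times\mathbb R$. Every limit $(m,B,a)$ satisfies $m=\mu+B$ and $I_\mu(m)\le a$ almost surely.*

*Proof.* For $\nu\in\mathcal P_+$ and $r\le t$, the rescaled form of (2.4) gives
$$\tfrac12\|X^\varepsilon_t-\nu\|^2\le\tfrac12\|X^\varepsilon_r-\nu\|^2+\int_r^t(f^\varepsilon,X^\varepsilon-\nu)\,du+e^\varepsilon_\nu,\tag{5.2}$$
where $e^\varepsilon_\nu\ge0$ does not depend on $r,t$ and tends to $0$ in $L^1$.

Take a finite $\eta$-net of $\mathcal P$ inside $\mathcal P_+$, and use the point of the net nearest to $X^\varepsilon_r$. This gives
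$$\|X^\varepsilon_t-X^\varepsilon_r\|^2\le C\Big(\eta^2+\sqrt{(t-r)a^\varepsilon}+\max_{\nu\in\text{net}}e_\nu^\varepsilon\Big).$$
So $X^\varepsilon$ is tight. By (2.1), $\|f^\varepsilon\|_{1-s}\le C\|h^\varepsilon\|_U$, so $B^\varepsilon$ is tight too.

By Skorokhod's theorem, assume that a subsequence converges almost surely, together with the $e_\nu^\varepsilon$ for a countable dense set of $\nu$. Then $f^\varepsilon\rightharpoonup f=\dot B$ in $L^2(0,1;H)$. For smooth $\varphi(t,x)$, Cauchy–Schwarz gives in the limit
$$\Big|\int_0^1\langle f,\varphi\rangle\,dt\Big|^2\le4a\int_0^1\!\!\int|\nabla\varphi|^2dm\,dt.$$
By Riesz's theorem, $f=-\operatorname{div}(mv)$ for some $v$ with $\iint|v|^2dm\,dt\le4a$.

Inequality (5.2) holds for $(m,f)$ without error term, for all $\nu\in\mathcal P$. Taking $\nu=m_r$ gives $\sup_{[r,t]}\|m-m_r\|\le2\int_r^t\|f\|$. So $m$ is absolutely continuous in $1+H$. Differentiating (5.2), we find for almost every $t$
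$$(f_t-\dot m_t,\ \nu-m_t)\le0\qquad\text{for all }\nu\in\mathcal P.$$
Choose first $\nu=m_{t-\tau}$ and then $\nu=(\mathrm{id}+\tau v_t)_\#m_t$. Divide by $\tau$ and let $\tau\downarrow0$, using $H^s\subset C^1$ in the second case. We get
$$(f_t-\dot m_t,-\dot m_t)\le0,\qquad(f_t-\dot m_t,f_t)\le0.$$
Adding these gives $\dot m=f=-\operatorname{div}(mv)$. Finally, solutions of the continuity equation satisfy $|\dot m_t|_{W_2}\le\|v_t\|_{L^2(m_t)}$ [AGS, Theorem 8.3.1]. Hence $I_\mu(m)\le a$. ∎

**Upper bound in Theorem 1(c).** For bounded continuous $\Phi$ on path space, the variational formula of Budhiraja and Dupuis [BD] states that
$$-\varepsilon\log\mathbb E\,e^{-\Phi(\rho_{\varepsilon\cdot})/\varepsilon}=\inf_h\mathbb E\Big[\tfrac12\int_0^1\|h\|_U^2\,dt+\Phi(X^{\varepsilon,h})\Big].$$
Here $h$ ranges over progressive controls for which $\int_0^1\|h\|_U^2$ is essentially bounded, and $X^{\varepsilon,h}$ solves (5.1).

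Apply Lemma 5.1 and Fatou's lemma to near-minimizers. The lower limit of the left side is then at least $\inf(I_\mu+\Phi)$. By Arzelà–Ascoli and lower semicontinuity, $I_\mu$ has compact sublevel sets. So this Laplace bound implies the large deviation upper bound [DE, §1.2].

**Lower bound.** Let $\mu$ have a density, let $O$ be open in path space, and let $m\in O$ with $I_\mu(m)<\infty$. Replacing $m$ by a fine piecewise geodesic interpolation does not increase $I_\mu$. So we may assume that $\dot m=-\operatorname{div}(mv)$ with $v$ bounded and $\frac14\iint|v|^2dm\,dt\le I_\mu(m)$.

Let $g_\eta$ be the heat kernel. Put $m^\eta=m*g_\eta$ and $v^\eta=((vm)*g_\eta)/m^\eta$. The field $v^\eta$ is smooth in $x$ uniformly in $t$, is bounded by $\|v\|_\infty$, and transports $m^\eta$. By Jensen's inequality,
$$\iint|v^\eta|^2dm^\eta\,dt\le\iint|v|^2dm\,dt.$$
Let $\tilde m^\eta$ be the image of $\mu$ under the flow of $v^\eta$. Then
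$$\|\tilde m^\eta_t-m^\eta_t\|_{L^1}\le\|\mu-\mu*g_\eta\|_{L^1}\to0.$$
Thus, as $\eta\to0$, we eventually have $\tilde m^\eta\in O$, and
$$J_\eta:=\tfrac14\iint|v^\eta|^2d\tilde m^\eta\,dt\le I_\mu(m)+o(1).$$

Fix $\eta$. Let $\mathbb Q^\varepsilon$ be the Girsanov transform under which $X=\rho_{\varepsilon\cdot}$ solves (5.1) with the bounded control $h=\sqrt{X/2}\,v^\eta$. By Lemma 5.1 and uniqueness for the continuity equation with field $v^\eta$, we have $X\to\tilde m^\eta$ in $\mathbb Q^\varepsilon$-probability. Hence $\mathbb Q^\varepsilon(X\in O)\to1$ and $\varepsilon\operatorname{Ent}(\mathbb Q^\varepsilon|\mathbb P)\to J_\eta$. The entropy inequality
$$\log\mathbb P(X\in O)\ge-\frac{\operatorname{Ent}(\mathbb Q^\varepsilon|\mathbb P)+\log2}{\mathbb Q^\varepsilon(X\in O)}$$
gives the lower bound. Varadhan's formula follows because $(\mathcal P,W_2)$ is a geodesic space. ∎

**Proof of Theorem 1(d).** An invariant measure $\pi$ exists because $P_t$ is Feller and $\mathcal P$ is compact. Part (b) gives uniqueness and the convergence rate.

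By (2.5) and invariance, $\pi(\mathcal P_+)=1$. Let $O\subset\mathcal P$ be open and nonempty. For $\mu\in\mathcal P_+$, part (c) gives $P_t(\mu,O)>0$ for all small $t$. Hence
$$\pi(O)=\int\!\!\int_0^1P_t(\mu,O)\,dt\,\pi(d\mu)>0.$$
If $\pi(N)=0$, the continuous function $P_t1_N$ vanishes $\pi$-almost everywhere, and so everywhere. ∎

This completes the proof of Theorem 1.

## 6. The gradient and a chain rule

From now on, $\operatorname{Lip}$ refers to the norm of $H$. Let $\mathcal C$ be the space of Lipschitz functions $u:\mathcal P\to\mathbb R$ such that, at every $\mu\in\mathcal P_+$, the derivative
$$\partial_zu(\mu)=\lim_{\varepsilon\to0}\frac{u(\mu+\varepsilon z)-u(\mu)}\varepsilon$$
exists for all $z\in H^k$ and is linear in $z$. It is a Banach space with norm $\|u\|_\infty+\operatorname{Lip}u$.

For $u\in\mathcal C$, we have $\partial_zu(\mu)=\langle\varphi,z\rangle$ for a unique $\varphi\in H^s$, with $\|\varphi\|_s\le\operatorname{Lip}u$. By density, any Lipschitz extension of $u$ to $1+H$ has this derivative in every direction $z\in H$. The Wasserstein gradient is $Du(\mu,\cdot)=\nabla\varphi$, and
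$$\|Du(\mu,\cdot)\|_{C^1}\le C\operatorname{Lip}u.\tag{6.1}$$
We set $Du=0$ outside $\mathcal P_+$. This choice is immaterial, because $\rho_t\in\mathcal P_+$ for almost every $t$.

**Proposition 6.1.** *$P_TF\in\mathcal C$ for every bounded Borel $F$ and every $T>0$.*

*Proof.* We may assume $T\le1$. Fix $\mu\in\mathcal P_+$, and finitely many $z_i\in H^k$ and $\lambda_i\in\mathbb R$ with $\sum\lambda_iz_i=0$. It suffices to show that
$$\sum_i\lambda_i\,\frac{P_TF(\mu+\varepsilon_iz_i)-P_TF(\mu)}{\varepsilon_i}\to0\qquad\text{as all }\varepsilon_i\to0.\tag{6.2}$$
Indeed, two terms give the Cauchy criterion and three terms give linearity.

Let $\sigma_i,y_i,h_i$ be the objects of §4 for $\nu=\mu+\varepsilon_iz_i$. Then $Y_i=y_i/\varepsilon_i$ solves
$$dY_i=-A^s(A^kY_i+b_iY_i)\,dt+\Sigma[g_iY_i]\,dW,\qquad Y_i(0)=z_i.$$
Here $b_i$ and $g_i$ are the difference quotients of $-r^{-q}$ and $\sqrt r$ between $\rho$ and $\sigma_i$.

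Fix $T'<T$. By the maximal inequality, (3.3) and interpolation, $\sigma_i\to\rho$ in probability, uniformly on $[0,T']\times\mathbb T$. In the same sense, $b_i\to b=q\rho^{-q-1}$ and $g_i\to g=1/(2\sqrt\rho)$.

The sum $Y=\sum\lambda_iY_i$ starts from $0$ and solves
$$dY=-A^s(A^kY+bY+r_1)\,dt+\Sigma[gY+r_2]\,dW,$$
where $r_1=\sum\lambda_i(b_i-b)Y_i$ and $r_2=\sum\lambda_i(g_i-g)Y_i$. Since $4g^2\le1+b$, the drift of $\|Y\|^2$ is at most
$$-\|Y\|_k^2+2\|r_1\|_{L^2}^2+2\|r_2\|_{L^2}^2.$$
Let $\tau$ be the first time at which some $\|b_i-b\|_\infty+\|g_i-g\|_\infty$ is at least $\eta$. By (4.1), $\mathbb E\int_0^{\tau\wedge T'}\|Y\|_k^2\,dt\le C\eta^2$, while $\mathbb P(\tau<T')\to0$. Hence $\|Y\|_k\to0$ in measure on $\Omega\times[0,T]$.

By (4.2), $\sum\lambda_ih_i/\varepsilon_i\to0$ in measure. By (4.3), this sum is bounded in $L^2(\Omega\times[0,T];U)$, so it tends weakly to $0$. Now (4.4) gives (6.2), since its right side is $O(\varepsilon_i^2)$. ∎

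**Proposition 6.2.** *Let $G$ be bounded Borel, and let $g$ be Borel with $\|g_t\|_\infty\le C(T-t)^{-\gamma}$. Put $u_t=P_{T-t}G+\int_t^TP_{r-t}g_r\,dr$. Then $u_t\in\mathcal C$ for $t<T$, and every solution of (1.1) satisfies, for $t\le T$,*
$$u_t(\rho_t)+\int_0^tg_r(\rho_r)\,dr=u_0(\rho_0)+\sqrt2\int_0^t\big\langle\sqrt{\rho_r}\,Du_r(\rho_r),dW_r\big\rangle.$$

*Proof.* Dominated convergence gives $u_t\in\mathcal C$. The left side is a bounded martingale in the filtration of $W$, so it equals $u_0(\rho_0)+\int_0^t\langle Z,dW\rangle$ for some $Z$. We must identify $Z$.

*Reductions.* The integrand depends linearly and $L^2$-continuously on the terminal value. Integrating in $r$, it therefore suffices to treat $g=0$. Replacing $(T,G)$ by $(T',P_{T-T'}G)$ with $T'\uparrow T$, we may assume that $G$ is continuous. The functions $a^{-1}\int_0^aP_rG\,dr$ then converge uniformly to $G$ as $a\to0$, and the corresponding gradients converge by Theorem 1(b). So we may assume $\|u_t-u_{t'}\|_\infty\le C|t-t'|$.

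*Short-time behaviour.* Let $\rho$ start from $m\in\mathcal P_+$. Put
$$Y_\tau=(\rho_\tau-m)/\sqrt\tau,\qquad X_\tau=\Sigma[\sqrt m]W_\tau/\sqrt\tau.$$
The law of $X_\tau$ does not depend on $\tau$, and $\mathbb E\|X_\tau\|^2=c$. Since $\rho_t\to m$ uniformly, each Fourier coefficient of $Y_\tau-X_\tau$ tends to $0$ in probability.

Also $(V(m)-V(\rho_t))_+\to0$ boundedly, by lower semicontinuity. So (2.4) gives $\limsup\mathbb E\|Y_\tau\|^2\le c$. For any finite-rank Fourier projection $\Pi$, Fatou's lemma then gives
$$\limsup_{\tau\to0}\mathbb E\|(1-\Pi)Y_\tau\|^2\le\mathbb E\|(1-\Pi)X_1\|^2.$$
Therefore $\|Y_\tau-X_\tau\|\to0$ in probability.

*Identification.* It follows that $\tau^{-1/2}(u_{t+\tau}(\rho_\tau)-u_t(m))-\partial_{X_\tau}u_t(m)$ tends to $0$ in probability. It is also bounded in $L^2$. Hence, for $e\in U$,
$$\tau^{-1}\mathbb E_m\big[u_{t+\tau}(\rho_\tau)\langle e,W_\tau\rangle\big]\to\sqrt2\,\langle\sqrt m\,Du_t(m),e\rangle.$$
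By the Markov property, the left side at $m=\rho_t$ equals $\mathbb E[\tau^{-1}\int_t^{t+\tau}\langle Z_r,e\rangle\,dr\mid\mathcal F_t]$. For almost every $t$, this tends to $\langle Z_t,e\rangle$ in $L^2$. ∎

## 7. Fokker–Planck and HJB equations

Fix $T>0$ and an idiosyncratic diffusivity $\kappa\ge0$. A *controlled solution* is a triple $(\rho,W,\alpha)$, on some stochastic basis, where $\alpha_t(x)$ is a bounded progressive vector field and
$$d\rho=\big(\kappa\Delta\rho-\operatorname{div}(\rho\alpha)\big)dt-A^sV'(\rho)\,dt+\Sigma[\sqrt\rho]\,dW.$$

Let $\mathcal H(t,x,\mu,p)$ be Borel, bounded at $p=0$, and uniformly Lipschitz in $p$. With $\mathcal L$ the generator of $P_t$, consider
$$\partial_tu+\mathcal Lu+\mathcal N_t(u_t)=0,\qquad u_T=G,\tag{7.1}$$
where
$$\mathcal N_t(u)(\mu)=\int\big[\kappa\operatorname{div}_xDu(\mu,x)-\mathcal H(t,x,\mu,Du(\mu,x))\big]\mu(dx).$$
As in the Hilbert space theory [FGS], a *mild solution* is a Borel function $u$ with $\sup_{t<T}(T-t)^\gamma\|u_t\|_{\mathcal C}<\infty$ such that
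$$u_t=P_{T-t}G+\int_t^TP_{r-t}\,\mathcal N_r(u_r)\,dr\qquad\text{everywhere on }\mathcal P.\tag{7.2}$$

**Theorem 2.**

**(a)** *Let $b(t,x,\mu)$ be bounded and Borel. From every initial measure there is a controlled solution with $\alpha_t=b(t,\cdot,\rho_t)$, and it is unique in law. It is Markov, and its transition operators satisfy $\operatorname{Lip}(P^b_{t,r}F)\le C(r-t)^{-\gamma}\|F\|_\infty$, with $C=C(T,\kappa,\|b\|_\infty)$.*

**(b)** *For every bounded Borel $G$, equation (7.1) has a unique mild solution. In particular, $u_t$ is $W_1$-Lipschitz on all of $\mathcal P$, with constant $C(T-t)^{-\gamma}$.*

**(c)** *Suppose that $\mathcal H=\max_{a\in\mathbb A}\{-a\cdot p-\ell(t,x,\mu,a)\}$, where $\mathbb A\subset\mathbb R^d$ is compact and $\ell$ is bounded, Borel and continuous in $a$. Then, for every $\mu\in\mathcal P$,*
$$u_0(\mu)=\min\ \mathbb E\Big[G(\rho_T)+\int_0^T\!\!\int\ell(t,x,\rho_t,\alpha_t(x))\,\rho_t(dx)\,dt\Big].$$
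*The minimum is over $\mathbb A$-valued controlled solutions starting from $\mu$, and it is attained by a feedback control.*

*Proof.* **The fixed point.** By (6.1), $\|\mathcal N_r(u)-\mathcal N_r(u')\|_\infty\le C\|u-u'\|_{\mathcal C}$. By Theorem 1(b) and Proposition 6.1, $\|P_tF\|_{\mathcal C}\le Ct^{-\gamma}\|F\|_\infty$ for $t\le T$.

Use the norm $\sup_te^{-\beta(T-t)}(T-t)^\gamma\|u_t\|_{\mathcal C}$. The right side of (7.2) maps the corresponding Banach space to itself, with Lipschitz constant at most
$$C\sup_{\tau\le T}\ \tau^{1-\gamma}\int_0^1x^{-\gamma}(1-x)^{-\gamma}e^{-\beta\tau x}\,dx.$$
This tends to $0$ as $\beta\to\infty$, which proves (b).

**Removing the drift.** We have $\kappa\Delta\rho-\operatorname{div}(\rho\alpha)=\Sigma[\sqrt\rho]h^\alpha$, where
$$h^\alpha=\sqrt{\rho/2}\,(\alpha-\kappa\nabla\log\rho).$$
For nonnegative periodic functions, Taylor's formula gives $|\nabla\rho|^2\le2\rho\|\nabla^2\rho\|_\infty$. Hence $\|h^\alpha\|_U^2\le C(1+\|\rho\|_k)$.

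By (2.1), the forcing is bounded in $H$. So (2.5) shows that $\int_0^T\|\rho\|_k^2\,dt$ has all exponential moments, both for controlled solutions and for solutions of (1.1). Novikov's condition therefore holds in both directions. Girsanov's theorem and Theorem 1(a) give existence and uniqueness in law in (a).

**Verification.** Take any controlled solution. Under an equivalent measure, it solves (1.1) with the Wiener process $W+\int h^\alpha dt$. Apply Proposition 6.2 with $g=\mathcal N(u)$, and note that
$$\sqrt2\,\langle\sqrt\rho\,Du,h^\alpha\rangle=\int(\alpha\cdot Du+\kappa\operatorname{div}Du)\,d\rho.$$
It follows that, under the original measure,
$$u_t(\rho_t)-\int_0^t\!\!\int\big[\mathcal H(r,x,\rho_r,Du_r)+\alpha_r\cdot Du_r\big]d\rho_r\,dr\tag{7.3}$$
is a local martingale. It is bounded, so it is a martingale.

In the setting of (c), the cost therefore equals
$$u_0(\mu)+\mathbb E\int_0^T\!\!\int(\ell+\mathcal H+\alpha\cdot Du)\,d\rho\,dt\ \ge\ u_0(\mu).$$
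Equality holds for a measurable selection of the maximizer in $\mathcal H$ at $p=Du$.

Finally, take $\mathcal H=-b\cdot p$, with terminal time $r$ and terminal value $F$. By (7.3), $\mathbb E[F(\rho_r)\mid\mathcal F_t]=u_t(\rho_t)$ whenever $\alpha$ is the feedback $b$ on $[t,r]$. This gives the Markov property and the estimate in (a). ∎

## 8. Mean field games without monotonicity

Let $\kappa>0$ and $S_t=e^{\kappa t\Delta}$. Let $\mathcal H$ be as in §7, and assume also that $\mathcal H_p$ exists and is uniformly Lipschitz in $p$. Let $\mathcal G(x,\mu)$ be bounded, Borel, and uniformly Lipschitz in $x$. We assume neither continuity nor monotonicity in $\mu$. Put
$$\Theta_t(\rho,v)=S_{T-t}\,\mathcal G(\cdot,\rho_T)-\int_t^TS_{r-t}\,\mathcal H(r,\cdot,\rho_r,v_r)\,dr.$$
An *equilibrium* is a controlled solution together with a bounded progressive field $v$ such that
$$\alpha_t=-\mathcal H_p(t,\cdot,\rho_t,v_t),\qquad v_t=\nabla Y_t,\qquad Y_t=\mathbb E[\Theta_t(\rho,v)\mid\mathcal F_t].$$
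The last identity is the mild form of the backward stochastic HJB equation of a player with dynamics $dX=a\,dt+\sqrt{2\kappa}\,dB$. In this model the common noise acts on the population density. An individual player feels it only through the costs.

**Theorem 3.** *From every $\mu\in\mathcal P$ there is an equilibrium, and it is unique in law. There is a single bounded function $\mathcal U$ such that every equilibrium satisfies $Y_t=\mathcal U(t,\cdot,\rho_t)$. Moreover,*
$$|\mathcal U(t,x,\mu)-\mathcal U(t,x',\mu')|\le C|x-x'|+C(T-t)^{-\gamma}W_1(\mu,\mu').$$

*Proof.* We use a Girsanov decoupling in the spirit of [D]. For a bounded Borel field $w(t,x,\mu)$, let $b=-\mathcal H_p(t,x,\mu,w)$. Define
$$\mathcal U^w(t,\cdot,\mu)=\mathbb E^b_{t,\mu}\,\Theta_t(\rho,w(\rho)),\qquad\Psi(w)=\nabla_x\mathcal U^w,$$
where $w(\rho)_r=w(r,\cdot,\rho_r)$ and $\mathbb E^b_{t,\mu}$ refers to the process of Theorem 2(a).

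The heat kernel gradient estimate gives
$$\|\Psi(w)_t\|_\infty\le C+C\int_t^T(r-t)^{-1/2}(1+\|w_r\|_\infty)\,dr.$$
So $\Psi$ preserves the set $\mathcal B=\{w:|w_t|\le Ke^{\beta_0(T-t)}\}$ for suitable $K$ and $\beta_0$.

Let $w\in\mathcal B$. Consider any controlled solution with $\alpha=-\mathcal H_p(\cdot,\rho,v)$, and suppose that $|v_r-w(\rho)_r|\le m\,e^{\beta(T-r)}$ almost everywhere. We claim that
$$\big|\nabla\mathbb E[\Theta_t(\rho,v)\mid\mathcal F_t]-\Psi(w)(t,\cdot,\rho_t)\big|\le C\beta^{-1/2}\,m\,e^{\beta(T-t)},\tag{8.1}$$
with $C$ independent of $\beta$ and $m$.

First, replacing $v$ by $w(\rho)$ changes $\nabla\Theta_t$ by at most $Cm\int_t^T(r-t)^{-1/2}e^{\beta(T-r)}dr$. This is of the required size.

Next, change the drift from $\alpha$ to $b$ on $[t,T]$. The Girsanov integrand $\sqrt{\rho/2}\,(b-\alpha)$ is bounded in $U$ by $C\min(1,me^{\beta(T-r)})$. So its density $R$ satisfies
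$$\mathbb E[(R-1)^2\mid\mathcal F_t]\le C\beta^{-1}m^2e^{2\beta(T-t)}.$$
The variable $\nabla\Theta_t(\rho,w(\rho))$ is bounded uniformly over $w\in\mathcal B$. By the Markov property in Theorem 2, its conditional expectation under the new measure is $\Psi(w)(t,\cdot,\rho_t)$. This proves (8.1).

Choose $\beta$ with $C\beta^{-1/2}\le1/2$. Apply (8.1) with $v=w'(\rho)$, $w'\in\mathcal B$, to the corresponding feedback solution started at $(t,\mu)$. This shows that $\Psi$ is a contraction on $\mathcal B$ for the norm $\sup e^{-\beta(T-t)}|w|$. Its fixed point $w$ gives an equilibrium, and we set $\mathcal U=\mathcal U^w$.

For an arbitrary equilibrium, let $m$ be the essential supremum of $e^{-\beta(T-t)}|v_t-w(\rho)_t|$. Then (8.1) gives $m\le m/2$, so $v=w(\rho)$. Theorem 2(a) now yields uniqueness in law, the identity $Y_t=\mathcal U(t,\cdot,\rho_t)$, and the Lipschitz bound in $\mu$. The bound in $x$ holds because $\nabla_x\mathcal U=w$ is bounded. ∎
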